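\documentclass[a4paper, leqno, 11pt]{article}
\usepackage{amsmath, amssymb, amsthm, enumerate}

\newtheorem{itheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{conjecture}{Conjecture}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\step}[1]{\medskip\noindent\underline{Step~#1}.}

\title{The dynamical Manin--Mumford conjecture for
regular polynomial endomorphisms of the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the dynamical Manin--Mumford conjecture for all regular polynomial
endomorphisms of the affine plane in characteristic zero, with no condition
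at infinity. Over $\overline{\Q}$ we also prove the dynamical Bogomolov
conjecture for these maps.
\end{abstract}

\section{Introduction}
Zhang \cite[Conjecture~2.5]{zha} conjectured that a subvariety in which the
preperiodic points of a polarized endomorphism are Zariski dense is itself
preperiodic. Elliptic curves with complex multiplication give
counterexamples \cite{gtz}, but Dujardin, Favre and Ruggiero \cite{dfr}
expected the statement to hold without exception for the following maps.

A polynomial map $f(z,w)=(P(z,w),Q(z,w))$ of degree $d\geq 2$ is
{\em regular} if it extends to an endomorphism of $\PP^2$. It then induces a
rational map $f_\infty$ of degree $d$ on the line at infinity. An irreducible
curve $C$ is {\em preperiodic} if $f^m(C)=f^n(C)$ for some $m>n\geq 0$.

\begin{conjecture}
Let $f$ be a regular polynomial endomorphism of $\A^2$ over an algebraically
closed field of characteristic zero. An irreducible curve $C\subset\A^2$
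which contains infinitely many preperiodic points of $f$ is preperiodic.
\end{conjecture}

Up to conjugacy, these maps are the endomorphisms of $\PP^2$ having a totally
invariant line. They include $(z^d,w^d)$, for which the conjecture is the
classical theorem on roots of unity on a plane curve.

The closest earlier result is the main theorem of \cite{dfr}. It proves the
conjecture when some point of $C$ at infinity does not fall into a
superattracting cycle of $f_\infty$. The proof compares $C$ with a
super-stable manifold, at a place where that point lies in the Julia set of
$f_\infty$. A superattracting point has no such place, and this case was left
open. The conjecture is also known for product maps \cite{gny}. Related
results treat very general endomorphisms of $\PP^N$ \cite{fak}, periodic
points of lifts of Frobenius \cite{xie}, and automorphisms of H\'enon type
\cite{gau-zha}.

We remove the condition at infinity.

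\begin{itheorem}\label{dmm}
The conjecture holds for every regular polynomial endomorphism of $\A^2$ and
every irreducible curve.
\end{itheorem}

The same argument applies to points of small canonical height $\hat h_f$.

\begin{itheorem}\label{bog}
Let $f$ be a regular polynomial endomorphism of $\A^2$ and $C$ an irreducible
curve, both defined over $\overline{\Q}$. If $C$ is not preperiodic, then
there is $\varepsilon>0$ such that only finitely many
$x\in C(\overline{\Q})$ satisfy $\hat h_f(x)<\varepsilon$.
\end{itheorem}

As in the proofs of the Bogomolov conjecture by Ullmo \cite{ull} and Zhang
\cite{zha2}, we compare equidistribution on two varieties. If the curves
$f^n(C)$ are distinct, their canonical measures tend to that of the plane. We
show that the normalized logarithm of an equation of $f^n(C)$ must then have
its maximum close to its mean. On the line at infinity this logarithm is
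explicit, and a theorem of Lopes \cite{lop} separates its maximum from its
mean unless all points of $C$ at infinity are exceptional for $f_\infty$.
That case is handled by changing the compactification. We do not use the main
theorem of \cite{dfr}; we do use \cite{gny} for one residual case.

\section{Reduction of the problem}\label{sec:red}
Let $k$ be a finitely generated field over which $f$ and $C$ are defined. We
replace it by a finite extension whenever necessary. Call $C$ {\em small} if
it contains infinitely many preperiodic points, or if $k$ is a number field
and $C$ contains a sequence of distinct points with $\hat h_f\to 0$. Both
theorems say that a small curve is preperiodic. Since $f$ is finite, the
curves $f^n(C)$ are small if $C$ is. So we may replace $C$ by one of them,
and $f$ by an iterate.

We shall use weighted compactifications, which occur in the work of Favre and
Jonsson \cite{fav-jon}. Give $z$ and $w$ coprime positive integer weights $a$
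and $b$, and write $\Phi^+$ for the part of highest weight of a polynomial
$\Phi$. We say that $f$ is {\em $(a,b)$-regular} if $P^+$ and $Q^+$ have
weights $da$ and $db$, and vanish together only at the origin. Such a map
extends to an endomorphism of $X=\PP(1,a,b)$ polarized by ${\cal O}(ab)$.

The boundary $L=X\setminus\A^2$ is a projective line with coordinate
$t=w^a/z^b$. We have $f^*L=dL$, and $f$ acts on $L$ by the map
\[
 f_\infty(t)=(Q^+)^a/(P^+)^b
\]
of degree $d$. Denote by $\overline C$ the closure of $C$ in $X$. A point of
$L$ is {\em exceptional} if its backward orbit under $f_\infty$ is finite.
The exceptional points form a completely invariant set with at most two
elements, which is the same for all iterates of $f_\infty$.

The next two propositions leave only one case to be treated.

\begin{proposition}\label{cases}
Let $f$ be regular and $C$ an irreducible curve. After replacing $f$ by $f^2$
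and making a linear change of coordinates, one of the following holds.
\begin{enumerate}[{\rm (1)}]
\item For some $(a,b)$, the map $f$ is $(a,b)$-regular and
 $\overline C\cap L$ contains a point which is not exceptional.
\item $Q\in k[w]$, and $C$ is a line $w=c$.
\item $P\in k[z]$ and $Q\in k[w]$.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{easy}
In cases {\rm (2)} and {\rm (3)}, a small curve is preperiodic.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{cases}]
Suppose that (1) fails for $(a,b)=(1,1)$. Then we may assume that the points
of $C$ at infinity are among $[z:w]=[1:0]$ and $[0:1]$, and that each of them
is its own only preimage.

Let $\gamma$ be a branch of $C$ at $[1:0]$. The only monomial of degree $d$
in $Q$ is $w^d$, and $z^d$ occurs in $P$. Put
\[
 s_\gamma=\frac{\ord_\gamma w}{\ord_\gamma z},\qquad
 s_0=\max\Bigl(\{0\}\cup\Bigl\{\frac{i}{d-j}\Bigm|
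 z^iw^j \text{ occurs in } Q,\ j<d\Bigr\}\Bigr),
\]
with $s_\gamma=-\infty$ if $w$ vanishes on $C$. Both numbers are less than
$1$. Let $s=\max\{s_\gamma,s_0\}$.

Suppose $s>0$, and write $s=b/a$ in lowest terms, so that $a>b\geq1$. For
these weights, $P^+$ is a nonzero multiple of $z^d$, while $Q^+$ has weight
$db$ and contains $w^d$. Hence $f$ is $(a,b)$-regular and $f_\infty$ is a
polynomial in $t$. The branch $\gamma$ meets $L$ at a finite point
$t_\gamma$, because $s_\gamma\leq s$. We claim that $t_\gamma$ is not
exceptional.

If $s>s_0$, then $f_\infty$ is a multiple of $t^d$, and $t_\gamma\neq0$
because $s_\gamma=s$. The claim follows.

If $s=s_0$, then $Q^+$ has at least two monomials, and hence a factor
$w^a-\tau z^b$ with $\tau\neq0$. So $\tau$ is a root of $f_\infty$ of
multiplicity at least $a\geq2$. A polynomial with a finite exceptional point
$t_0$ has the form $t_0+c(t-t_0)^d$, and has no nonzero multiple root. The
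claim follows again.

Thus (1) holds unless $s=0$. In that event $Q\in k[w]$, and $w$ has no pole
at $\gamma$. Exchanging $z$ and $w$ gives the same alternative for a branch
at $[0:1]$. Suppose no branch leads to (1). If $C$ passes through both
points, we get (3). If it passes through only one, say $[1:0]$, then $w$ has
no pole on $C$, and we get (2).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{easy}]
In case (2), either $c$ is the second coordinate of a preperiodic point, or
$k$ is a number field and $\hat h_Q(c)\leq\inf_C\hat h_f=0$. So $c$ is
preperiodic for $Q$, and $C$ is preperiodic for $f$.

Case (3) is covered by Ghioca, Nguyen and Ye \cite{gny}. They proved that,
for two rational functions of the same degree $d\geq2$ which are not Latt\`es
maps, an irreducible curve in $\PP^1\times\PP^1$ is preperiodic if it
contains infinitely many preperiodic points (over $\C$), or a sequence of
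distinct points with canonical height tending to $0$ (over $\overline{\Q}$).
A polynomial is never a Latt\`es map.
\end{proof}

\section{The maximum and the mean of a potential}\label{sec:pot}
In this section we work over $\C$. We use the Bedford--Taylor calculus for
bounded plurisubharmonic functions \cite{bed-tay}, \cite{gue-zer}.

Let $\omega$ be the Fubini--Study form of mass $1$ on $\PP^2$, and let
$T=\omega+dd^c\rho$ be a positive current with $\rho$ continuous. A function
$u$ is {\em $T$-psh} if $u+\rho$ is $\omega$-plurisubharmonic; we then put
$T_u=T+dd^cu\geq0$. Every such $u$ is a decreasing limit of continuous
$T$-psh functions. By the Chern--Levine--Nirenberg inequality, $u$ is
integrable for $T_\psi\wedge T$ whenever $\psi$ is bounded and $T$-psh.

Since $\rho$ is continuous, the probability measure
$T_u\wedge T=T_u\wedge\omega+dd^c(\rho T_u)$ depends weakly continuously on
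$u$ for the $L^1$ topology. Integrating by parts for continuous $u$ and
passing to a decreasing limit, we obtain
\begin{equation}\label{parts}
 \int u\,dd^c\psi\wedge T=\int\psi\,dd^cu\wedge T
\end{equation}
for every $T$-psh $u$ and every continuous $T$-psh $\psi$. In the same way,
\[
 \int u\,(T^2-\omega^2)=\int\rho\,dd^cu\wedge(T+\omega),
\]
so $u\mapsto\int u\,T^2$ is continuous. Hence the $T$-psh functions with
$\int u\,T^2=0$ form a compact subset of $L^1$. By Hartogs' lemma,
$u\mapsto\sup u$ is continuous on it.

The first proposition is an energy argument of the kind used to prove
uniqueness for the Monge--Amp\`ere equation \cite{blo}. Note that $u$ need
not be constant, since $T$ may be degenerate.

\begin{proposition}\label{maxmean}
If $u$ is $T$-psh and $T_u\wedge T=T^2$, then $\sup u=\int u\,T^2$.
\end{proposition}

\begin{proof}
We may assume $\sup u<0$. Choose continuous $T$-psh functions $u_j\leq0$
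decreasing to $u$, and put $v_j=e^{u_j}$ and $v=e^u$. These take values in
$[0,1]$. They are $T$-psh, because the exponential is convex with derivative
between $0$ and $1$ on the negative axis.

We first show that
\begin{equation}\label{energy}
 e_j:=\int dv_j\wedge d^cv_j\wedge T\longrightarrow0.
\end{equation}
By (\ref{parts}) and the hypothesis,
$\int u\,T_{v_j}\wedge T=\int u\,T^2$. The measures $T_{v_j}\wedge T$ tend to
$T_v\wedge T$, and $u$ is upper semicontinuous. Hence
$\int u\,dd^cv\wedge T\geq0$. Using $dv_j=v_j\,du_j$, the inequalities
$v\leq v_j\leq1$, and (\ref{parts}), we get
\begin{align*}
 e_j&\leq\int dv_j\wedge d^cu_j\wedge T
     =\int v_j\,T^2-\int v_j\,T_{u_j}\wedge T\\
 &\leq\int v_j\,T^2-\int v\,T_{u_j}\wedge T
     =\int(v_j-v)\,T^2-\int u_j\,dd^cv\wedge T.
\end{align*}
By monotone convergence the last expression tends to
$-\int u\,dd^cv\wedge T\leq0$. This proves (\ref{energy}).

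Let $\eta$ be a smooth $1$-form and $\psi$ a continuous $T$-psh function.
Integration by parts and the Cauchy--Schwarz inequality bound both
$\int v_j\,d\eta\wedge T$ and $\int v_j\,dd^c\psi\wedge T$ by a constant
times $e_j^{1/2}$. Therefore the current $R=vT$ is closed, and
\begin{equation}\label{orth}
 \int v\,dd^c\psi\wedge T=0.
\end{equation}

Both $R$ and $T-R$ are closed and positive. Their local potentials are upper
semicontinuous and have a continuous sum, so they are continuous. As
$H^{1,1}(\PP^2)$ has dimension one, we can write
\[
 R=mT+dd^c\psi
\]
with $0<m\leq1$ and $\psi$ continuous and $T$-psh.

Next we check that $R\wedge T=v\,T^2$. Take smooth $\omega$-plurisubharmonic
functions $\rho_i$ decreasing uniformly to $\rho$. Then
\[
 R\wedge(\omega+dd^c\rho_i)=v\,T\wedge(\omega+dd^c\rho_i).
\]
The left side tends to $R\wedge T$. The right side tends to $v\,T^2$ by the
Bedford--Taylor convergence theorem, since $v$ is locally a difference of
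bounded plurisubharmonic functions.

Comparing total masses gives $\int v\,T^2=m$, and (\ref{orth}) gives
\[
 \int v^2\,T^2=\int v\,R\wedge T=m\int v\,T^2=m^2.
\]
So $v=m$, that is, $u=\log m$, almost everywhere for $T^2$. The domination
principle \cite[Corollary~2.5]{begz} says that an $\omega$-plurisubharmonic
function which is at most $\rho+c$ almost everywhere for
$(\omega+dd^c\rho)^2$ is at most $\rho+c$ everywhere. Hence $u\leq\log m$ on
$\PP^2$.
\end{proof}

On the line, the equality of maximum and mean is very restrictive.

\begin{proposition}\label{line}
Let $h$ be a rational map of $\PP^1$ of degree at least $2$, with measure of
maximal entropy $\mu_h$. Let $E=\sum_i c_i\delta_{p_i}$ be a probability
measure on finitely many fixed points of $h$, with all $c_i>0$. Let $\varphi$
be an upper semicontinuous potential with $dd^c\varphi=E-\mu_h$. If some
$p_i$ is not exceptional, then $\sup\varphi>\int\varphi\,d\mu_h$.
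\end{proposition}

\begin{proof}
Suppose $\sup\varphi=\int\varphi\,d\mu_h=0$. The set $\{\varphi=0\}$ is
closed and has full measure, so it contains the Julia set $J$. Since
$\varphi(p_i)=-\infty$, each $p_i$ lies in a Fatou component $\Omega_i$. Let
$G_i$ be the Green function of $\Omega_i$ with pole $p_i$, extended by zero,
and $\nu_i$ the harmonic measure of $\Omega_i$ seen from $p_i$.

Away from the points $p_i$, the function $\varphi$ is continuous; it is
harmonic on the Fatou set and vanishes on $J$. So $\varphi=-\sum c_iG_i$, and
each $G_i$ tends to zero at $J$. Taking $dd^c$, we find
\[
 \mu_h=\sum_i c_i\nu_i.
\]
The map $h:\Omega_i\to\Omega_i$ is proper and fixes $p_i$, whence
$h_*\nu_i=\nu_i$. As $\mu_h$ is ergodic, $\nu_i=\mu_h$ for every $i$.

Now we apply the theorem of Lopes \cite{lop} (see also \cite{oku-sta}): if
$\infty$ is a fixed point of $h$ in the Fatou set, and $\mu_h$ is the
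harmonic measure of $J$ seen from $\infty$, then $h$ is a polynomial. Sending
$p_i$ to $\infty$, we see that every $p_i$ is exceptional, contrary to the
hypothesis.
\end{proof}

\section{The proof for the case of a non-exceptional point}\label{sec:main}
By Section~\ref{sec:red}, Theorems~\ref{dmm} and~\ref{bog} follow from the
next statement.

\begin{theorem}\label{main}
Let $f$ be $(a,b)$-regular and $C$ a small curve. If $\overline C\cap L$
contains a point which is not exceptional, then $C$ is preperiodic.
\end{theorem}

We begin with notation. Let $\Phi$ be an irreducible equation of $C$, of
weight $D$. Then $(\Phi^+)^{ab}$ is a form of degree $D$ in $z^b$ and $w^a$.
Let $E_C$ be its divisor on $L$ divided by $D$. This is the intersection
cycle $\overline C\cdot L$, normalized to be a probability measure. The
projection formula and $f^*L=dL$ give
\begin{equation}\label{push}
 E_{f(C)}=(f_\infty)_*E_C.
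\end{equation}

Fix for the moment an embedding $\sigma:k\to\C$. Give $x_0$ weight $1$, and
denote homogenization by a tilde. Put $F=(x_0^d,\tilde P,\tilde Q)$ and
\[
 \|(x_0,z,w)\|=\max\{|x_0|,|z|^{1/a},|w|^{1/b}\},\qquad
 G=\lim_{n\to\infty}d^{-n}\log\|F^n\|.
\]
The limit is uniform on $\C^3\setminus\{0\}$, so $G$ is continuous and
plurisubharmonic there. The function $g=G(1,\cdot,\cdot)$ on $\C^2$ satisfies
$g\geq0$ and $g\circ f=d\cdot g$; we put $g=\infty$ on $L$.

The canonical measures $\mu_X$ and $\mu_C$ are the probability measures
proportional to $(dd^cg)^2$ and $dd^cg\wedge[C]$. They do not charge $L$.
Since $\mu_X$ is $f$-invariant, it is carried by $\{g=0\}$. We add a
superscript $\sigma$ to these objects when the embedding varies.

We need two groups of known results. Let $\hat h$ be the canonical height of
$(X,f,{\cal O}(ab))$. If $k$ is not a number field, it is taken with respect
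to a nef and big polarization of $k$ in the sense of Moriwaki. If $k$ is a
number field and $f$ is also regular, then $\hat h$ is at most a constant
times $\hat h_f$ on $\A^2$. So a small curve contains distinct points with
$\hat h\to0$, and this is how smallness will be used over number fields.

\medskip\noindent
{\bf Heights} (\cite{zha} for number fields; \cite{mor} and
\cite[Chapters~5 and~6]{yua-zha} in general). Heights are nonnegative, and a
point has height zero exactly when it is preperiodic. A curve containing
distinct points with heights tending to zero has height zero. If a section
$s$ of ${\cal O}(ab)$ has canonical norm at most $1$ everywhere and does not
vanish identically on $\overline C$, then the height of $\overline C$ is at
least that of the cycle $\overline C\cdot\operatorname{div}s$. Here heights
of cycles are not divided by degrees.

\medskip\noindent
{\bf Equidistribution} (\cite{yua} for number fields; \cite{mor},
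\cite[\S5.4]{yua-zha} and \cite{che-mor} in general). Choose a transcendence
basis $\theta_1,\dots,\theta_r$ of $k$. Let $\Sigma$ be the set of embeddings
$\sigma:k\to\C$ with all $|\sigma(\theta_i)|=1$, with the probability measure
lifted from the Haar measure of the $r$-torus. When $r=0$ it is a finite set.

Let $V$ be $X$ or a geometrically irreducible curve in $X$ over $k$. Let
$x_j\in V(\overline k)$ be a sequence of which every proper closed subset of
$V$ contains only finitely many terms. Assume that the $x_j$ are preperiodic,
or that $r=0$ and $\hat h(x_j)\to0$. Let $[x_j]^\sigma$ be the uniform
probability measure on the images of $x_j$ under the extensions of $\sigma$
to $\overline k$. Then
\begin{equation}\label{equi}
 \int_\Sigma\int\chi(\sigma,\cdot)\,d[x_j]^\sigma\,d\sigma
 \longrightarrow
 \int_\Sigma\int\chi(\sigma,\cdot)\,d\mu_V^\sigma\,d\sigma
\end{equation}
for every bounded function $\chi$ on $\Sigma\times X(\C)$ which is measurable
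in the first variable and continuous in the second. (The statement for
continuous $\chi$ implies this one by density.)

\begin{lemma}\label{small}
If $C$ is small, then
\begin{enumerate}[{\rm (1)}]
\item every point of $\overline C\cap L$ is preperiodic;
\item for almost every $\sigma$, the measure $\mu_C^\sigma$ is carried by
 $\{g^\sigma=0\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\PP^2$ over a number field this is in \cite[\S1]{dfr}.

The section $x_0^{ab}$ has canonical norm $e^{-abg}\leq1$, at the
non-archimedean places as well, and $\overline C$ has height zero. So all
points of $\overline C\cap L$ have height zero, which gives (1).

For (2), apply (\ref{equi}) to $V=\overline C$ and $\chi=\min\{g^\sigma,1\}$.
The left side is zero for preperiodic points. Over a number field it is at
most a constant times $\hat h(x_j)$.
\end{proof}

We prove Theorem~\ref{main} by contradiction. By Lemma~\ref{small}\,(1), we
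may replace $f$ and $C$ by iterates so as to be in the following situation.

\begin{setup}\label{setup}
The curves $C_n=f^n(C)$, $n\geq0$, are small, pairwise distinct and defined
over $k$. The points of $\overline C\cap L$ are $k$-rational and fixed by
$f_\infty$, and one of them is not exceptional. By (\ref{push}), the measure
$E=E_{C_n}$ does not depend on $n$.
\end{setup}

\begin{proof}[Proof of Theorem~\ref{main}]
\leavevmode

\step{I}
We find an embedding $\sigma$ for which all the measures $\mu_{C_n}^\sigma$
are carried by $\{g^\sigma=0\}$, and a sequence of finite convex combinations
of them tends weakly to $\mu_X^\sigma$.

Fix $\chi$ as in (\ref{equi}), and enumerate the irreducible curves of $X$
over $\overline k$ as $\Gamma_1,\Gamma_2,\dots$. By equidistribution on
$\overline C_n$, we can choose $x_n\in C_n$ such that:
\begin{itemize}
\item $x_n$ is preperiodic, or $r=0$ and $\hat h(x_n)<1/n$;
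\item $x_n$ lies on no $\Gamma_i\neq\overline C_n$ with $i\leq n$;
\item the double integrals of $\chi$ against $[x_n]^\sigma$ and against
 $\mu_{C_n}^\sigma$ differ by less than $1/n$.
\end{itemize}
As the $C_n$ are distinct, each $\Gamma_i$ contains only finitely many $x_n$.
Equidistribution on $X$ therefore yields
\begin{equation}\label{weak}
 \int_\Sigma\int\chi(\sigma,\cdot)\,
 d(\mu_{C_n}^\sigma-\mu_X^\sigma)\,d\sigma\longrightarrow0.
\end{equation}

Let $\chi_1,\chi_2,\dots$ be dense in the unit ball of the continuous
functions on $X(\C)$. The maps
\[
 \sigma\longmapsto
 \Bigl(2^{-i}\int\chi_i\,d(\mu_{C_n}^\sigma-\mu_X^\sigma)\Bigr)_{i\geq1}
\]
form a bounded sequence in the Hilbert space $L^2(\Sigma;\ell^2)$, which
tends weakly to zero by (\ref{weak}). By Mazur's lemma, a sequence of convex
combinations tends to zero in norm, and a subsequence does so almost
everywhere. In view of Lemma~\ref{small}\,(2), almost every $\sigma$ has the
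required properties. We fix one and drop it from the notation.

\step{II}
We pass from $X$ to $\PP^2$.

Let $\pi(x_0,x_1,x_2)=(x_0,x_1^a,x_2^b)$. It induces the quotient map
$\PP^2\to X$ by a group of order $ab$. The function $G\circ\pi$ is
logarithmically homogeneous of degree one. So it defines a current $T$ on
$\PP^2$ as in Section~\ref{sec:pot}. Let $\Phi_n$ be an irreducible equation
of $C_n$, of weight $D_n$, and put
\[
 u_n=\frac{1}{D_n}\log|\tilde\Phi_n\circ\pi|-G\circ\pi.
\]
This is a $T$-psh function on $\PP^2$. Multiplying $\Phi_n$ by a complex
constant, we arrange that $\int u_n\,T^2=0$.

The measures $T^2$ and $T_{u_n}\wedge T$ are the unique group-invariant
measures whose images under $\pi$ are $\mu_X$ and $\mu_{C_n}$. By Step~I they
are carried by $\{g\circ\pi=0\}$, and there are convex combinations $U_j$ of
the $u_n$ such that
\begin{equation}\label{limit}
 T_{U_j}\wedge T\longrightarrow T^2.
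\end{equation}

\step{III}
Let $L'\subset\PP^2$ be the line $x_0=0$. We show that
$\int_{L'}u_n\,T\geq0$.

For $M>0$, the function
\[
 \psi_M=\max\{\log|x_0|-G\circ\pi,\,-M\}=-\min\{g\circ\pi,M\}
\]
is continuous and $T$-psh. It vanishes on the supports of $T^2$ and
$T_{u_n}\wedge T$. Hence (\ref{parts}) gives
\[
 \int u_n\,T_{\psi_M}\wedge T
 =\int u_n\,T^2+\int\psi_M\,(T_{u_n}-T)\wedge T=0.
\]
As $M\to\infty$, the measures $T_{\psi_M}\wedge T$ tend to $[L']\wedge T$.
The inequality follows because $u_n$ is upper semicontinuous. (Bedford and
Jonsson \cite{bed-jon} compare means over the plane and over the line at
infinity in this way in their formula for Lyapunov exponents.)

\step{IV}
We find $\xi\in L'$ and $\delta>0$ such that $u_n(\xi)\geq\delta$ for all
$n$.

In the homogeneous coordinates $(z^b,w^a)$ of $L$, the function
$ab\,G(0,z,w)$ is the homogeneous Green function of $f_\infty$. Hence
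$ab\,u_n|_{L'}=\varphi_n\circ\pi$, where
\[
 dd^c\varphi_n=E_{C_n}-\mu_{f_\infty}=E-\mu_{f_\infty}.
\]
Moreover $\pi$ sends $[L']\wedge T$ to $\mu_{f_\infty}$. Let $\varphi$ be the
potential of $E-\mu_{f_\infty}$ with $\int\varphi\,d\mu_{f_\infty}=0$. Then
$\varphi_n-\varphi$ is a constant, and it is nonnegative by Step~III. By
Proposition~\ref{line}, $\varphi(p)>0$ at some point $p\in L$. Take
$\xi\in\pi^{-1}(p)$ and $\delta=\varphi(p)/ab$.

\step{V}
Since $\xi$ does not depend on $n$, the convex combinations $U_j$ satisfy
\[
 \int U_j\,T^2=0,\qquad \sup U_j\geq U_j(\xi)\geq\delta.
\]
By compactness, a subsequence converges in $L^1$ to a $T$-psh function $u$
with $\int u\,T^2=0$ and $\sup u\geq\delta$. By (\ref{limit}) we have
$T_u\wedge T=T^2$. This contradicts Proposition~\ref{maxmean}.
\end{proof}

\section{Examples}
Steps~I--V use only the properties listed in Setup~\ref{setup}, and not the
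fact that the curves form an orbit. So they also give a finiteness statement.

\begin{remark}\label{finite}
Let $E$ be a probability measure on finitely many fixed points of $f_\infty$,
which charges a point that is not exceptional. Then only finitely many small
curves $C$ defined over $k$ satisfy $E_C=E$.
\end{remark}

The first two examples below lie outside the hypothesis of \cite{dfr}. The
third shows why the change of compactification is needed.

\begin{itemize}
\item Let $f=(z^2+\ell_1,\ w^2-z^2+\ell_2)$, where $\ell_1$ and $\ell_2$ are
 arbitrary polynomials of degree at most one. Then $f_\infty(t)=t^2-1$ has
 the superattracting cycle $\{0,-1\}$, which is not exceptional.
 Theorem~\ref{main} applies, with $(a,b)=(1,1)$, to any small curve whose
 points at infinity fall into this cycle.

\item Let $f=(z^2+\ell,\ w^2-z+\alpha w+\beta)$ with $\deg\ell\leq1$, and let
 $C$ be the parabola $w^2=z$. In $\PP^2$, its only point at infinity is
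 exceptional. For the weights $(2,1)$ we have $f_\infty(t)=(t-1)^2$, and
 $\overline C$ meets $L$ at $t=1$. This point is no longer exceptional,
 although it lies in the superattracting cycle $\{0,1\}$. When
 $\ell=\alpha=\beta=0$, the map exchanges $C$ and the line $w=0$.

\item Let $f=(z^d,w^d)$. The curves $z=w^n$ with $n\geq2$ are invariant and
 defined over $\Q$, and they meet the line at infinity of $\PP^2$ only at
 $[1:0]$. So Remark~\ref{finite} fails when $E$ is carried by exceptional
 points.
\end{itemize}

\end{document}
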